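\documentclass[12pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\e}{\varepsilon}
\newcommand{\Asa}{A_{\mathrm{sa}}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{Failure of the approximation property for the full $C^*$-algebra of a free group}
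\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Approximation of the identity of a $C^*$-algebra by operators of finite rank is considered.
We prove that the full $C^*$-algebra of the free group on two generators does not have
Grothendieck's approximation property. Moreover, no $C^*$-algebra that contains it has even the
compact approximation property. It follows that the full $C^*$-algebra of a linear group has the
approximation property exactly when the group is amenable. The proof uses an effect also observed by Kashin,
Konyagin, and Temlyakov: a sparse spectrum, whose normalized Dirichlet kernel is uniformly close to
that of a much larger spectrum, is an obstacle to reproducing operators of small rank. We iterate
this effect in wreath products and combine it with a discretization inequality for functions with
values in the dual of a $C^*$-algebra.
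\end{abstract}

\section{Introduction}
\label{Int}

Approximation properties of operator algebras associated with groups have been studied intensively
since the 1970s (see the book \cite{BO} and the survey \cite{dlS}). Most of the known negative results
concern approximation by completely bounded maps. Much less is known when the algebra is treated
simply as a Banach space. In this paper we solve the Banach space problem for the full $C^*$-algebra of a
free group. We begin with the definitions and with a short account of the earlier results.

A Banach space $X$ has the {\it approximation property} (AP) if for every compact set
$\cK\subset X$ and every $\e>0$ there is a bounded linear operator $T:X\to X$ of finite rank such that
$$
\sup_{x\in\cK}\|Tx-x\|\le \e .
$$
If $T$ is only required to be compact, we obtain a weaker property, the {\it compact approximation
property} (CAP). The systematic study of the AP goes back to Grothendieck \cite{Gr}. The first space
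without it was constructed by Enflo \cite{En} in 1973. For later constructions see \cite{Da} and
the survey \cite{Cas}. The first example that was not built for the purpose is due to Szankowski.

\begin{Theorem}[\cite{Sz}]\label{IT1}
The algebra $\cB(\ell_2)$ of all bounded operators on $\ell_2$ does not have the AP.
\end{Theorem}

This space is not separable, and group $C^*$-algebras have long been regarded as a likely source of
natural separable examples. Let $\Gamma$ be a discrete group. The {\it full $C^*$-algebra}
$C^*(\Gamma)$ is the completion of the space of finite sums $\sum c_g g$ in the norm
$$
\Big\|\sum_g c_g g\Big\| := \sup_\pi \Big\|\sum_g c_g\pi(g)\Big\|,
$$
where $\pi$ runs over all unitary representations of $\Gamma$. If only the left regular
representation $\lambda$ is used, we obtain the {\it reduced $C^*$-algebra} $C^*_\lambda(\Gamma)$. For
$\Gamma=\Z^d$ both norms coincide with the uniform norm of a trigonometric polynomial. Denote by $\bF_m$ the
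free group on $m$ generators. The following two results are classical.

\begin{Theorem}[\cite{Ha1}]\label{IT2}
The algebra $C^*_\lambda(\bF_2)$ has the AP, and the approximating operators can be taken to be contractions.
\end{Theorem}

\begin{Theorem}[\cite{Wa}]\label{IT3}
The algebra $C^*(\bF_2)$ is not exact.
\end{Theorem}

Theorem \ref{IT3} excludes approximation of the identity of $C^*(\bF_2)$ by finite rank operators with
uniformly bounded completely bounded norms (see \cite{BO}, Ch.~12). It leaves open whether
$C^*(\bF_2)$ has the AP. This problem is stated, for instance, in de la Salle's ICM address (\cite{dlS},
Section 2.2), where $C^*(\bF_2)$ is one of the two candidates proposed for a natural separable space without
the AP. The other candidate, $C^*_\lambda(SL_3(\Z))$, is not treated here. Lafforgue and de la Salle
\cite{LS} proved that it fails the operator space version of the AP. We also mention the recent
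paper of Huang and Xu \cite{HX}, who show that the Schatten class $S_p$ has the uniform
approximation property only for $p=2$, and who construct noncommutative $L_p$ spaces without the AP.

In Section \ref{D} we prove the following result.

\begin{Theorem}\label{IT4}
The algebra $C^*(\bF_2)$ does not have the AP. Moreover, no $C^*$-algebra containing $C^*(\bF_2)$ as a
$C^*$-subalgebra has the CAP.
\end{Theorem}

Since $C^*(\bF_2)$ embeds into $\cB(\ell_2)$, Theorem \ref{IT4} contains Theorem \ref{IT1}, which is not
used in the proof. It also gives a complete answer for linear groups.

\begin{Corollary}\label{IC1}
If a discrete group $\Gamma$ contains $\bF_2$, then $C^*(\Gamma)$ does not have the CAP. If $\Gamma$ is a
group of invertible matrices over a field, taken with the discrete topology, then $C^*(\Gamma)$ has the AP if and only if $\Gamma$ is amenable.
\end{Corollary}

We derive Theorem \ref{IT4} from a conditional result. Below $M_p$ is the algebra of complex $p\times p$
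matrices, $m\in\N$, and $\gamma\in(0,1]$.

\medskip
{\bf Condition L$(m,\gamma)$.} The $C^*$-algebra $A$ contains elements $u_1,\dots,u_m$ of norm at most
one such that for all $p,q\in\N$, all $c_1,\dots,c_m\in M_p$, and all unitary $U_1,\dots,U_m\in M_q$ we have
\be\label{I1}
\gamma\Big\|\sum_{k=1}^m c_k\otimes U_k\Big\| \le \Big\|\sum_{k=1}^m c_k\otimes u_k\Big\|_{M_p(A)}.
\ee

In the language of operator spaces, $A$ contains the maximal operator space $\ell_1^m$ with distortion at most $1/\gamma$.

\begin{Theorem}\label{IT5}
Let a $C^*$-algebra $A$ satisfy Condition L$(m,\gamma)$ with $m\ge (16/\gamma)^{1536}$. Then there exists
a compact set $\cK\subset A$ with the following property: For any $C^*$-algebra $B$ containing $A$ as a
$C^*$-subalgebra and any compact linear operator $T:A\to B$ we have
$$
\sup_{x\in\cK}\|Tx-x\|>1 .
$$
\end{Theorem}

Our argument is related to the paper of Kashin, Konyagin, and Temlyakov \cite{KKT} on discretization of
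the uniform norm. They study operators of finite rank that reproduce the trigonometric polynomials with a given
spectrum $Q$. Such operators are given by generalized de la Vall\'ee Poussin kernels, that is, by
polynomials of small $L_1$ norm with coefficients equal to one on $Q$. In Section 4 of \cite{KKT} they
find an obstacle to the existence of such kernels with few terms. A random set $Q\subset\{1,\dots,K\}$ of
about $N\ge \log K$ elements satisfies
\be\label{I2}
\Big\|\frac1N\sum_{k\in Q}e^{ikx}-\frac1K\sum_{k=1}^K e^{ikx}\Big\|_\infty \le C\Big(\frac{\log K}{N}\Big)^{1/2},
\ee
and this closeness of two normalized Dirichlet kernels forces a good kernel for $Q$ to have many
more than $N$ terms.

In a commutative group this effect is limited, because $2^{4|Q|}$ additional terms are always enough (\cite{KKT},
Theorem 3.1). In Section \ref{A} we show that in noncommutative groups the effect can be iterated
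without limit. We start from a spectrum of fixed cardinality in an iterated wreath product and reach
arbitrarily large spectra by steps of the type (\ref{I2}). Each step takes place on cosets of an abelian subgroup, and the errors
decay very fast.

These abelian subgroups are finite, so they do not lift to the free group. In Section \ref{B} we overcome this
difficulty by a discretization inequality which involves only functionals on the algebra and needs no lifting.
In Section \ref{C} we prove Theorem \ref{IT5}, and in Section \ref{D} we apply it. In Section \ref{E}
we comment on the origin of the techniques and on two remaining questions.

\section{Spectra with close Dirichlet kernels}
\label{A}

Let $\Z_2$ be the field with two elements. We call a group {\it dyadic} if it is isomorphic to $\Z_2^d$ for some $d\in\N$.
Characters of a dyadic group $H$ take the values $\pm1$, and we denote the set of characters by $\widehat H$. For a probability
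measure $\sigma$ on $H$ define
$$
\D_\sigma(\chi):=\sum_{h\in H}\sigma(h)\chi(h),\qquad \chi\in\widehat H .
$$
If $\sigma$ is uniform on a set $Q$, this is the Dirichlet kernel of the spectrum $Q$ divided by $|Q|$.
For a function $f=\sum_\chi c_\chi\chi$ on $H$ and two probability measures $\sigma,\sigma'$ we have
\be\label{A1}
\Big|\int f\,d\sigma-\int f\,d\sigma'\Big|\le \|\D_\sigma-\D_{\sigma'}\|_\infty\sum_\chi|c_\chi| .
\ee

The role of the random spectrum in (\ref{I2}) will be played by the graph of a random quadratic map.

\begin{Lemma}\label{AL1}
Let $s,d\in\N$, where $s$ is divisible by $4$ and $d\le s^2/2$. Set $W:=\Z_2^{2s}$. There exists a map $q:W\to\Z_2^d$ such that
$q(v+w)-q(v)-q(w)$ is bilinear in $(v,w)$ and
\be\label{A2}
\Big|\frac1{|W|}\sum_{w\in W}\chi_1(w)\chi_2(q(w))\Big|\le 2^{-s/4}
\ee
for every character $\chi_1$ of $W$ and every nontrivial character $\chi_2$ of $\Z_2^d$.
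\end{Lemma}

\begin{proof}
Choose $s\times s$ matrices $C_1,\dots,C_d$ over $\Z_2$ independently and uniformly. Each of their $2^d-1$ nontrivial linear
combinations is uniformly distributed. A matrix of rank at most $s/4$ is a product of an $s\times (s/4)$ matrix and an
$(s/4)\times s$ matrix. Hence the proportion of such matrices is at most $2^{-s^2/2}$. Since $(2^d-1)2^{-s^2/2}<1$,
we can fix the $C_k$ so that all nontrivial combinations have rank greater than $s/4$.

For $w=(a,b)\in\Z_2^s\times\Z_2^s$ set $q(w):=(a^TC_kb)_{k=1}^d$. The bilinearity is clear. The mean in (\ref{A2}) is the mean of
$(-1)^{a^TCb+a^Tc+b^Tc'}$, where $C$ is a nontrivial combination and $c,c'\in\Z_2^s$. The mean over $a$ vanishes unless
$Cb=c$. The proportion of such $b$ is at most $2^{-s/4}$.
\end{proof}

We now iterate. We write $*$ for convolution of measures on a group and $\delta_g$ for the unit mass at $g$.
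It is important in the next statement that $m$ and the triples $(H_j,\sigma_j,\sigma_j')$ do not depend on $\e$.

\begin{Proposition}\label{AP1}
Let $l\in\N$, $R_j:=2^{3^jl}$ for $j\ge0$, and $m:=R_0^{768}$. There exist dyadic groups $H_j$ and probability measures
$\sigma_j,\sigma_j'$ on $H_j$, $j=0,1,\dots$, satisfying
\be\label{A3}
\|\D_{\sigma_j}-\D_{\sigma_j'}\|_\infty\le R_j^{-8}
\ee
and having the following property. For any $\e>0$ there are a number $N$, a finite group $G$ containing copies of
$H_0,\dots,H_{N-1}$, and probability measures $\mu_0,\dots,\mu_N$ on $G$ such that

{\rm (i)} $\mu_0=m^{-1}\sum_{k=1}^m\delta_{g_k}$ for some, not necessarily distinct, $g_1,\dots,g_m\in G$;

{\rm (ii)} for each $j<N$ there are probability measures $\alpha_j,\beta_j$ on $G$ with
$$
\mu_j=\alpha_j*\sigma_j*\beta_j,\qquad \mu_{j+1}=\alpha_j*\sigma_j'*\beta_j;
$$

{\rm (iii)} $\mu_N(g)\le\e$ for all $g\in G$.
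\end{Proposition}

\begin{proof}
First, we define the triples. For $i\ge0$ set
$$
s_i:=96\cdot 9^i\,l,\qquad W_i:=\Z_2^{2s_i},\qquad V_i:=W_i\times W_i,
$$
and let $\nu_i$ be the uniform probability measure on $V_i$. The dimension of $V_{i+1}$ equals $36s_i\le s_i^2/2$.
Let $q_i:W_i\to V_{i+1}$ be the map from Lemma \ref{AL1}. Denote by $X_i$ the dyadic group of all maps from $V_i$ to
$V_{i+1}$. We identify $V_{i+1}$ with the subgroup of constant maps. For $w\in W_i$ define $x_w,y_w\in X_i$ by
$$
x_w(v,v'):=q_i(v+w),\qquad y_w(v,v'):=q_i(v'+w),\qquad (v,v')\in V_i .
$$
Let $\xi_i$ and $\zeta_i$ be the distributions of $x_w$ and $y_w$ for uniformly distributed $w\in W_i$. Set $H_{2i}:=H_{2i+1}:=X_i$ and
$$
\sigma_{2i}:=\xi_i,\quad \sigma_{2i}':=\xi_i*\nu_{i+1},\qquad
\sigma_{2i+1}:=\zeta_i,\quad \sigma_{2i+1}':=\nu_{i+1}*\zeta_i .
$$

We check (\ref{A3}) for $j=2i$. Let $\chi$ be a character of $X_i$ and let $\chi_2$ be its restriction to $V_{i+1}$.
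If $\chi_2$ is trivial, then the two kernels agree at $\chi$. Otherwise $\D_{\sigma_{2i}'}(\chi)=0$. Write
$$
x_w=x_0+b_w+q_i(w),\qquad b_w(v,v'):=q_i(v+w)-q_i(v)-q_i(w).
$$
The map $w\mapsto b_w$ is a homomorphism from $W_i$ to $X_i$, so $\chi_1(w):=\chi(b_w)$ is a character of $W_i$. Thus
$\chi(x_w)=\chi(x_0)\chi_1(w)\chi_2(q_i(w))$, and (\ref{A2}) gives
$$
|\D_{\sigma_{2i}}(\chi)|\le 2^{-s_i/4}=R_{2i+1}^{-8}\le R_{2i}^{-8}.
$$
The same computation with $y_w$ proves (\ref{A3}) for $j=2i+1$.

Second, we construct the group. Choose $n\in\N$ with $|V_n|\ge1/\e$ and set $N:=2n$. We define finite groups
$G_i\supset V_i$ and elements $t_i\in G_i$ for $i=n,n-1,\dots,0$. Let $G_n:=V_n$ and let $t_n$ be its neutral element. For $i<n$
let $G_i$ be the wreath product
$$
G_i:=G_{i+1}^{V_i}\rtimes V_i .
$$
Here $G_{i+1}^{V_i}$ is the group of all maps $f:V_i\to G_{i+1}$ with pointwise multiplication, and
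$zfz^{-1}=f(\cdot+z)$ for $z\in V_i$. We identify $G_{i+1}$ with the subgroup of constant maps, so that
$$
G_n\subset G_{n-1}\subset\dots\subset G_0=:G .
$$
Since $V_{i+1}\subset G_{i+1}$, the group $X_i$ is a subgroup of $G_{i+1}^{V_i}$. The two resulting embeddings of $V_{i+1}$
into $G_i$, through $X_i$ and through $G_{i+1}$, coincide. Define $t_i\in G_{i+1}^{V_i}$ by
$$
t_i(v,v'):=q_i(v)\,t_{i+1}\,q_i(v'),
$$
where the product is taken in $G_{i+1}$. For $z=(w,w')\in V_i$ we have $zt_iz^{-1}=x_wt_{i+1}y_{w'}$. The measure
$\nu_i*\delta_{t_i}*\nu_i$ does not change if $t_i$ is replaced by $zt_iz^{-1}$. Averaging over independent $w$ and $w'$, we obtain
\be\label{A4}
\nu_i*\delta_{t_i}*\nu_i=\nu_i*\xi_i*\delta_{t_{i+1}}*\zeta_i*\nu_i .
\ee

Third, we define the measures. Set $\phi_0:=\psi_0:=\nu_0$ and, for $i<n$,
$$
\phi_{i+1}:=\phi_i*\xi_i*\nu_{i+1},\qquad \psi_{i+1}:=\nu_{i+1}*\zeta_i*\psi_i .
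$$
Let $\mu_{2i}:=\phi_i*\delta_{t_i}*\psi_i$ for $i\le n$, and $\mu_{2i+1}:=\phi_{i+1}*\delta_{t_{i+1}}*\zeta_i*\psi_i$ for $i<n$.
The last factor of $\phi_i$ and the first factor of $\psi_i$ are equal to $\nu_i$. Therefore, by (\ref{A4}) and the definitions,
\begin{align*}
\mu_{2i}&=\phi_i*\xi_i*\delta_{t_{i+1}}*\zeta_i*\psi_i,\\
\mu_{2i+1}&=\phi_i*(\xi_i*\nu_{i+1})*\delta_{t_{i+1}}*\zeta_i*\psi_i,\\
\mu_{2i+2}&=\phi_i*(\xi_i*\nu_{i+1})*\delta_{t_{i+1}}*(\nu_{i+1}*\zeta_i)*\psi_i .
\end{align*}
This gives (ii). Property (i) holds because $\mu_0=\nu_0*\delta_{t_0}*\nu_0$ and $|V_0|^2=2^{8s_0}=m$. Finally,
$\mu_N$ is a convolution of probability measures, one of which is $\nu_n$. Hence $\mu_N(g)\le|V_n|^{-1}\le\e$.
\end{proof}

\section{Discretization in the dual of a $C^*$-algebra}
\label{B}

In this section we find a substitute for (\ref{A1}) for functions whose values are functionals on an arbitrary $C^*$-algebra $A$.
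Let $\Asa$ be the real Banach space of self-adjoint elements of $A$, let $\Asa^*$ be its real dual, and let
$$
\Asa(L):=\{y\in \Asa:\ \|y\|\le L\}.
$$
Every $\kappa\in \Asa^*$ has a Jordan decomposition $\kappa=\kappa^+-\kappa^-$, where $\kappa^\pm$ are positive
functionals and $\|\kappa\|=\|\kappa^+\|+\|\kappa^-\|$. Denote by $\cS$ the weak$^*$ compact set of positive functionals of
norm at most one. For $\kappa\in \Asa^*$, a positive functional $\omega$, and a nonempty set $Y\subset \Asa$ consider the characteristic
$$
J(\kappa,\omega,Y):=\sup_{y\in Y}\big(2\kappa(y)-\omega(y^2)\big).
$$

For a positive functional $\rho$ denote by $\cH_\rho$ the real Hilbert space obtained from $\Asa$ with the form
$\langle x,y\rangle:=\frac12\rho(xy+yx)$ by factoring out the null vectors and completing. Its norm is denoted by
$\|\cdot\|_\rho$. We use the same letter for an element of $\Asa$ and for its image in $\cH_\rho$. Let $\cP_\rho$ be the
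closure in $\cH_\rho$ of the set of positive elements of $\Asa(1)$. The next lemma is a form of Sakai's linear
Radon--Nikodym theorem (\cite{Sak}, Section 1.24). We include its short proof.

\begin{Lemma}\label{BL1}
For any functional $\psi$ with $0\le\psi\le\rho$ there is a unique $z_\psi\in\cH_\rho$ such that
$\psi(y)=\langle z_\psi,y\rangle$ for all $y\in \Asa$. It belongs to $\cP_\rho$. For two such functionals we have
\be\label{B1}
0\le\langle z_\psi,z_{\psi'}\rangle\le\|\psi\| .
\ee
\end{Lemma}

\begin{proof}
By the Cauchy--Schwarz inequality $\psi(y)^2\le\|\psi\|\psi(y^2)\le\|\psi\|\,\|y\|_\rho^2$. This gives existence and uniqueness of $z_\psi$.
Suppose that $z_\psi\notin\cP_\rho$. The set $\cP_\rho$ is closed, convex, and bounded, and $\Asa$ is dense in $\cH_\rho$.
Hence there is $y\in \Asa$ with
$$
\psi(y)>\sup_{b\in\cP_\rho}\langle b,y\rangle .
$$
Let $f_n(t):=\min(1,n\max(t,0))$. Then $f_n(y)$ is a positive element of $\Asa(1)$ commuting with $y$, and $f_n(y)y$ converges in
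norm to the positive part $y_+$ of $y$. So the supremum is at least $\rho(y_+)\ge\psi(y_+)\ge\psi(y)$, a contradiction.
Finally, $\langle z_\psi,b\rangle=\psi(b)\in[0,\|\psi\|]$ for positive $b\in \Asa(1)$. Since $z_{\psi'}\in\cP_\rho$, this implies (\ref{B1}).
\end{proof}

For a dyadic group $H$ and a function $F:H\to \Asa^*$ we write
$$
F(h)=\sum_{\chi\in\widehat H}\chi(h)\widehat F(\chi),\qquad \widehat F(\chi):=\frac1{|H|}\sum_{h\in H}\chi(h)F(h).
$$

\begin{Lemma}\label{BL2}
Let $\sigma,\sigma'$ be probability measures on a dyadic group $H$ with $\|\D_\sigma-\D_{\sigma'}\|_\infty\le\eta$. Let
$F:H\to \Asa^*$ satisfy $\sum_\chi\|\widehat F(\chi)\|\le K$. Then for any $\omega\in\cS$ and any $L,M>0$ we have
$$
\int J(F(h),\omega,\Asa(L))\,d\sigma\le\int J(F(h),\omega,\Asa(M))\,d\sigma'+K\Big(\frac{L^2}{M}+\eta M\Big).
$$
\end{Lemma}

\begin{proof}
List the positive functionals $M^{-1}\widehat F(\chi)^\pm$, $\chi\in\widehat H$, as $\psi_1,\dots,\psi_{2|H|}$. Then
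$$
F(h)=M\sum_k a_k(h)\psi_k,
$$
where each $a_k$ is a character or the negative of a character. Set $\psi:=\sum_k\psi_k$ and $\rho:=\omega+\psi$.
We have $\|\psi\|\le K/M$. In the notation of Lemma \ref{BL1} the functional $F(h)$ is represented in $\cH_\rho$ by the vector
$$
z(h):=M\sum_k a_k(h)z_{\psi_k}.
$$
Put $f(h):=\|z(h)\|_\rho^2$. For $y\in \Asa$ we have the identity
\be\label{B2}
2F(h)(y)-\omega(y^2)=f(h)-\|z(h)-y\|_\rho^2+\psi(y^2).
\ee
It implies
\be\label{B3}
J(F(h),\omega,\Asa(L))\le f(h)+KL^2/M .
\ee

Next, fix $h$. Let $\psi'$ be the sum of those $\psi_k$ for which $a_k(h)=1$, and let $\psi''$ be the sum of the others. Both are
dominated by $\rho$, and $z(h)=M(z_{\psi'}-z_{\psi''})$. A difference of two positive elements of $\Asa(1)$ lies in $\Asa(1)$.
Hence, by Lemma \ref{BL1}, the vector $z(h)$ lies in the closure of $\Asa(M)$ in $\cH_\rho$. Since $\psi(y^2)\ge0$, identity (\ref{B2}) gives
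\be\label{B4}
f(h)\le J(F(h),\omega,\Asa(M)).
\ee

Finally,
$$
f(h)=M^2\sum_{k,k'}\langle z_{\psi_k},z_{\psi_{k'}}\rangle\,a_k(h)a_{k'}(h).
$$
Up to sign, each product $a_ka_{k'}$ is a character. By (\ref{B1}) the coefficients
$M^2\langle z_{\psi_k},z_{\psi_{k'}}\rangle$ are nonnegative, and their sum is $M^2\langle z_\psi,z_\psi\rangle\le M^2\|\psi\|\le KM$.
Therefore (\ref{A1}) gives
\be\label{B5}
\int f\,d\sigma\le\int f\,d\sigma'+\eta KM .
\ee
The lemma follows from (\ref{B3}), (\ref{B5}), and (\ref{B4}).
\end{proof}

In the definition of the AP there is no bound on the norms of the operators. We can only control an operator on finite
dimensional subspaces chosen in advance. For this reason we now replace the balls in Lemma \ref{BL2} by finite sets
which do not depend on $F$ and $\omega$.

\begin{Proposition}\label{BP1}
Let $R\ge1$ and let $\sigma,\sigma'$ be probability measures on a dyadic group $H$ with $\|\D_\sigma-\D_{\sigma'}\|_\infty\le R^{-8}$.
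For any nonempty finite set $Y\subset \Asa(R^2)$ there exists a nonempty finite set $Y'\subset \Asa(R^6)$ with the following property.
Let $E$ be the real linear span of $Y\cup Y'$. Then for any $\omega\in\cS$ and any $F:H\to \Asa^*$ with
\be\label{B6}
\sum_\chi\big\|\widehat F(\chi)|_E\big\|\le R
\ee
we have
\be\label{B7}
\int J(F(h),\omega,Y)\,d\sigma<\int J(F(h),\omega,Y')\,d\sigma'+\frac3R .
\ee
\end{Proposition}

\begin{proof}
Let $\Omega$ be the set of pairs $(\omega,F)$ with $\omega\in\cS$ and $\sum_\chi\|\widehat F(\chi)\|\le R$, where the norms are taken in
$\Asa^*$. The norm is weak$^*$ lower semicontinuous, so $\Omega$ is compact in the product of the weak$^*$ topologies. For a nonempty finite set
$Y'\subset \Asa(R^6)$ let $\Omega(Y')$ be the set of those pairs in $\Omega$ that satisfy (\ref{B7}). Since $H$, $Y$, and $Y'$ are finite,
both sides of (\ref{B7}) are continuous on $\Omega$. Thus $\Omega(Y')$ is open in $\Omega$. It increases with $Y'$.

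Apply Lemma \ref{BL2} with $K=R$, $L=R^2$, $M=R^6$, and $\eta=R^{-8}$. Its error term equals $2/R$. For a given pair in $\Omega$ choose,
for each $h\in H$, an element of $\Asa(R^6)$ at which the supremum defining $J(F(h),\omega,\Asa(R^6))$ is attained to within $1/(2R)$.
These elements form a set $Y'$ for which the pair lies in $\Omega(Y')$. Hence the sets $\Omega(Y')$ cover $\Omega$, and by compactness
$\Omega(Y')=\Omega$ for one finite set $Y'$. We fix this set.

Now let $F$ satisfy only (\ref{B6}). By the Hahn--Banach theorem we can replace each $\widehat F(\chi)$ by a norm preserving extension of its
restriction to $E$. This changes neither side of (\ref{B7}), and the new pair belongs to $\Omega$.
\end{proof}

\section{Lower bound for approximation by compact operators}
\label{C}

We use two known theorems. The first is the Arveson--Wittstock extension theorem (see \cite{Pau}, Theorem 8.2).

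\begin{Theorem}[\cite{Pau}]\label{CT1}
Let $X$ be a linear subspace of a $C^*$-algebra $B$. Let $\Phi:X\to M_q$ be a linear map such that
$\mathrm{id}\otimes\Phi:M_p(X)\to M_p(M_q)$ is a contraction for every $p$. Then $\Phi$ extends to a linear contraction from $B$ to $M_q$.
\end{Theorem}

The second is the noncommutative little Grothendieck inequality of Pisier \cite{Pi}, in the form given by Haagerup (\cite{Ha2}, Appendix).

\begin{Theorem}[\cite{Pi}, \cite{Ha2}]\label{CT2}
For any bounded linear operator $S$ from a $C^*$-algebra $A$ to a Hilbert space there are states $\omega_1,\omega_2$ on $A$ such that
$$
\|Sx\|^2\le\|S\|^2\big(\omega_1(x^*x)+\omega_2(xx^*)\big),\qquad x\in A .
$$
\end{Theorem}

We also need two properties of Fourier coefficients on a finite group $G$. Let $\lambda$ be the left regular representation of
$G$ on $\ell_2(G)$, and let $\tau$ be the trace on $\cB(\ell_2(G))$ normalized by $\tau(I)=1$. For an operator $Z$ on $\ell_2(G)$ set
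$$
c_g(Z):=\tau(\lambda(g)^*Z),\qquad g\in G .
$$
The operators $\lambda(g)$ are orthonormal with respect to $\tau$. By the Bessel inequality
\be\label{C1}
\sum_{g\in G}|c_g(Z)|^2\le\tau(Z^*Z)\le\|Z\|^2 .
\ee
If $H\subset G$ is a dyadic subgroup and $\chi\in\widehat H$, then $p_\chi:=|H|^{-1}\sum_{h\in H}\chi(h)\lambda(h)$ is an orthogonal
projection with $\tau(p_\chi)=|H|^{-1}$. Hence for any $a,b\in G$
\be\label{C2}
\Big|\frac1{|H|}\sum_{h\in H}\chi(h)c_{ahb}(Z)\Big|=\big|\tau\big(p_\chi\lambda(a)^*Z\lambda(b)^*\big)\big|\le\frac{\|Z\|}{|H|}.
\ee

{\bf Proof of Theorem \ref{IT5}.} We begin with the construction of $\cK$. Choose $l\in\N$ such that $R_0=2^l$ satisfies
$$
128\gamma^{-2}\le R_0\le 256\gamma^{-2}.
$$
Then $R_0^{768}\le(16/\gamma)^{1536}\le m$. Discarding some of the $u_k$, we may assume that $m=R_0^{768}$. Let
$R_j,H_j,\sigma_j,\sigma_j'$ be as in Proposition \ref{AP1}. Since $R_{j+1}=R_j^3\ge4R_j$, we have
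\be\label{C3}
\sum_{j\ge0}\frac3{R_j}\le\frac4{R_0}\le\frac{\gamma^2}{32}.
\ee
Write $u_k=y_k'+iy_k''$ with $y_k',y_k''\in \Asa(1)$ and set
$$
Y_0:=\{\gamma y_k'/4,\ \gamma y_k''/4:\ k=1,\dots,m\}\subset \Asa(R_0^2).
$$
Suppose that a finite set $Y_j\subset \Asa(R_j^2)$ is defined. Apply Proposition \ref{BP1} to $R_j$, $H_j$, $\sigma_j$, $\sigma_j'$, and $Y_j$,
which is possible by (\ref{A3}). We obtain a finite set $Y_{j+1}\subset \Asa(R_j^6)=\Asa(R_{j+1}^2)$. Let $E_j$ be the real linear span of
$Y_j\cup Y_{j+1}$. Define
$$
\cK:=\{2u_k/\gamma:\ k=1,\dots,m\}\cup\bigcup_{j\ge0}\{y\in E_j:\ \|y\|\le 2/R_j\}.
$$
This set is compact, because the spaces $E_j$ are finite dimensional and $R_j\to\infty$.

Suppose that $T:A\to B$ is compact and $\|Tx-x\|\le1$ for all $x\in\cK$. Then
\be\label{C4}
\|Tu_k-u_k\|\le\gamma/2,\qquad k=1,\dots,m,
\ee
and
\be\label{C5}
\|Ty\|\le(1+R_j/2)\|y\|\le R_j\|y\|,\qquad y\in E_j,\quad j\ge0 .
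\ee
Let $b_1,\dots,b_r\in B$ be a $(\gamma/32)$-net for the image of the unit ball of $A$ under $T$. Choose $\e>0$ with
\be\label{C6}
8\|T\|^2r\e\le\gamma^2/128 .
\ee
For this $\e$ take $N$, $G$, $g_1,\dots,g_m$, and $\mu_0,\dots,\mu_N$ from Proposition \ref{AP1}. By (\ref{I1}) the $u_k$ are linearly
independent and the map $u_k\mapsto\gamma\lambda(g_k)$ satisfies the assumption of Theorem \ref{CT1}. So there is a linear contraction
$$
\Phi:B\to\cB(\ell_2(G)),\qquad \Phi(u_k)=\gamma\lambda(g_k),\quad k=1,\dots,m .
$$
Define $S:A\to\ell_2(G)$ by $(Sx)(g):=c_g(\Phi Tx)$. By (\ref{C4}) we have
$$
\re\,(Sy_k')(g_k)+\re\,i(Sy_k'')(g_k)=\re\,(Su_k)(g_k)\ge\gamma/2 .
$$
We average over $k$. For one of the two choices, $\theta=1$ and $y_k=y_k'$ for all $k$, or $\theta=i$ and $y_k=y_k''$ for all $k$, the functionals
$$
F_g(y):=\re\,\theta(Sy)(g),\qquad y\in \Asa,\quad g\in G,
$$
satisfy
\be\label{C7}
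\frac1m\sum_{k=1}^mF_{g_k}(y_k)\ge\frac\gamma4 .
\ee
For $\omega\in\cS$ set
$$
I_j(\omega):=\int J(F_g,\omega,Y_j)\,d\mu_j(g),\qquad j=0,\dots,N .
$$
We prove three estimates for these quantities.

First, $\gamma y_k/4\in Y_0$ and $\omega(y_k^2)\le1$. Property (i) of Proposition \ref{AP1} and (\ref{C7}) give for every $\omega\in\cS$
\be\label{C8}
I_0(\omega)\ge\frac1m\sum_{k=1}^m\Big(\frac\gamma2F_{g_k}(y_k)-\frac{\gamma^2}{16}\Big)\ge\frac{\gamma^2}{16}.
\ee

Second, fix $j<N$ and $a,b\in G$, and consider the function $F(h):=F_{ahb}$ on $H_j$. The characters of $H_j$ are real. Therefore (\ref{C2}) and (\ref{C5}) imply
$$
|\widehat F(\chi)(y)|\le\frac{\|\Phi Ty\|}{|H_j|}\le\frac{R_j\|y\|}{|H_j|},\qquad y\in E_j .
$$
Thus $F$ satisfies (\ref{B6}) with $E=E_j$ and $R=R_j$, and Proposition \ref{BP1} gives
$$
\int J(F_{ahb},\omega,Y_j)\,d\sigma_j(h)\le\int J(F_{ahb},\omega,Y_{j+1})\,d\sigma_j'(h)+\frac3{R_j}.
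$$
We integrate with respect to $d\alpha_j(a)\,d\beta_j(b)$. By property (ii) we get $I_j(\omega)\le I_{j+1}(\omega)+3/R_j$.
Summing over $j$ and using (\ref{C3}), we obtain for every $\omega\in\cS$
\be\label{C9}
I_0(\omega)\le I_N(\omega)+\frac{\gamma^2}{32}.
\ee

Third, we choose $\omega$ for which $I_N(\omega)$ is small. Let $P$ be the orthogonal projection of $\ell_2(G)$ onto the span of the $r$ vectors
$(c_g(\Phi b_k))_{g\in G}$, $k=1,\dots,r$. By (\ref{C1}) and the choice of the net,
$$
\|PS\|\le\|T\|,\qquad \|(I-P)S\|\le\gamma/32 .
$$
Apply Theorem \ref{CT2} to these two operators and let $\omega$ be the arithmetic mean of the four resulting states. Then for $y\in \Asa$
$$
\|PSy\|\le2\|T\|\,\omega(y^2)^{1/2},\qquad \|(I-P)Sy\|\le\frac\gamma{16}\,\omega(y^2)^{1/2}.
$$
Let $\{e_g\}$ be the standard basis of $\ell_2(G)$. Since
$(Sy)(g)=\langle PSy,Pe_g\rangle+\langle(I-P)Sy,e_g\rangle$, we have
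$$
|F_g(y)|\le C_g\,\omega(y^2)^{1/2},\qquad C_g:=2\|T\|\,\|Pe_g\|+\frac\gamma{16}.
$$
The inequality $2C_gt-t^2\le C_g^2$ now gives
$$
J(F_g,\omega,Y_N)\le C_g^2\le8\|T\|^2\|Pe_g\|^2+\frac{\gamma^2}{128}.
$$
The sum $\sum_g\|Pe_g\|^2$ equals the rank of $P$, which is at most $r$. By property (iii) and (\ref{C6}) we conclude that
\be\label{C10}
I_N(\omega)\le8\|T\|^2r\e+\frac{\gamma^2}{128}\le\frac{\gamma^2}{64}.
\ee

Inequalities (\ref{C8}), (\ref{C9}), and (\ref{C10}) give $\gamma^2/16\le3\gamma^2/64$. This contradiction proves Theorem \ref{IT5}.

\section{Group algebras}
\label{D}

We recall two standard facts (see \cite{BO}, Sections 2.5 and 2.6). If $\Lambda$ is a subgroup of a discrete group $\Gamma$, then the
natural map $C^*(\Lambda)\to C^*(\Gamma)$ is an injective $*$-homomorphism. If $\Gamma$ is amenable, then the identity of $C^*(\Gamma)$ is a
pointwise limit of contractions of finite rank, and so $C^*(\Gamma)$ has the AP.

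\medskip
{\bf Proof of Theorem \ref{IT4}.} For any $m$ the group $\bF_2$ contains a copy of $\bF_m$. Let $u_1,\dots,u_m\in C^*(\bF_m)\subset C^*(\bF_2)$
be its free generators. For any unitary matrices $U_1,\dots,U_m\in M_q$ there is a $*$-homomorphism $C^*(\bF_m)\to M_q$ sending $u_k$ to $U_k$.
It induces a $*$-homomorphism, and hence a contraction, from $M_p(C^*(\bF_m))$ to $M_p(M_q)$. Thus $A:=C^*(\bF_2)$ satisfies
Condition L$(m,1)$ for every $m$. Let $\cK\subset A$ be the compact set from Theorem \ref{IT5}.

Suppose that a $C^*$-algebra $B\supset A$ has the CAP. Then there is a compact operator $T:B\to B$ with $\|Tx-x\|\le1$ on $\cK$. Its restriction to $A$
contradicts Theorem \ref{IT5}. Taking $B=A$, we see that $C^*(\bF_2)$ has neither the CAP nor the AP. Theorem \ref{IT4} is established.

\medskip
{\bf Proof of Corollary \ref{IC1}.} If $\Gamma\supset\bF_2$, then $C^*(\Gamma)\supset C^*(\bF_2)$ and Theorem \ref{IT4} applies. Let $\Gamma$ be a
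nonamenable linear group. It has a finitely generated nonamenable subgroup. By the Tits alternative \cite{Ti}, a finitely generated linear group
either contains $\bF_2$ or has a solvable subgroup of finite index. In the second case it is amenable. Hence $\Gamma\supset\bF_2$.
The amenable case was recalled above.

\medskip
The constant $\gamma$ in Condition L allows us to weaken the assumption that $C^*(\bF_2)$ is a subalgebra.

\begin{Corollary}\label{DC1}
A $C^*$-algebra $B$ does not have the CAP in each of the following cases:

{\rm (a)} a closed subspace of $B$ is completely isomorphic to $C^*(\bF_2)$;

{\rm (b)} a $C^*$-subalgebra of $B$ has a quotient $*$-isomorphic to $C^*(\bF_2)$.
\end{Corollary}

\begin{proof}
In case (a) let $\iota$ be a complete isomorphism of $C^*(\bF_2)$ onto the subspace, normalized by $\|\iota\|_{cb}=1$. The elements $\iota(u_k)$
satisfy (\ref{I1}) with $\gamma=\|\iota^{-1}\|_{cb}^{-1}$, which does not depend on $m$. In case (b) we lift the elements $u_k/2$ to elements of norm at most one.
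The quotient map is completely contractive, so the lifts satisfy (\ref{I1}) with $\gamma=1/2$. In both cases we apply Theorem \ref{IT5} with $A=B$ and large $m$.
\end{proof}

\section{Discussion}
\label{E}

We close with some comments on the proof and on the scope of Theorem \ref{IT5}.

\medskip
{\bf 6.1. De la Vall\'ee Poussin kernels.} Proposition \ref{AP1} shows directly that Theorem 3.1 of \cite{KKT} has no analog for general finite
groups. Take the group $G$ from that proposition and $Q:=\{g_1,\dots,g_m\}$. Suppose that $\V=\sum_g c(g)\lambda(g)$ satisfies $c=1$ on $Q$ and
$\tau(|\V|)\le2$. The Fourier coefficients of the function $h\mapsto c(ahb)$ on $H_j$ are $\tau(p_\chi\lambda(a)^*\V\lambda(b)^*)$. The
projections $p_\chi$ are mutually orthogonal, so the sum of the absolute values of these coefficients is at most $2$. By (\ref{A1}) and (\ref{A3})
$$
\Big|\int c\,d\mu_N\Big|\ge1-2\sum_jR_j^{-8}\ge\frac12 .
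$$
Since $|c|\le2$, the kernel $\V$ has at least $1/(4\e)$ nonzero terms. Here $\e$ is arbitrary, while $|Q|\le m$.

\medskip
{\bf 6.2. Origin of the techniques.} Comparison of successive averages of an operator is the scheme of \cite{En}, \cite{Da}, and \cite{Sz}.
In those papers the averages are traces, which are linear in the operator. Our averages $I_j(\omega)$ are not linear, and the test elements $Y_j$
are found by compactness.

Chains of measures on a group, in which successive terms are almost indistinguishable, are central in
\cite{LS} and in Oppenheim's paper \cite{Op}, where a central subgroup is enlarged by means of the Heisenberg relations. The use of a pseudorandom orbit in an
abelian normal subgroup, and its iteration in wreath products, come from the constructions of expanders in \cite{ALW} and \cite{RSW}.

The quadratic function $f$ in the proof of Lemma \ref{BL2} plays the role that the ``pretty good measurement'' plays in quantum
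information theory (see \cite{BK} and \cite{KT}).

\medskip
{\bf 6.3. Two questions.} We made no attempt to optimize the exponent $1536$ in Theorem \ref{IT5}. A restriction of power type is necessary. Indeed, for the coordinate
functions $z_1,\dots,z_m$ on the torus $\T^m$ we have
$$
\Big\|\sum_k c_k\otimes U_k\Big\|\le m^{1/2}\Big\|\sum_kc_k^*c_k\Big\|^{1/2}\le m^{1/2}\Big\|\sum_kc_k\otimes z_k\Big\| .
$$
So the algebra of continuous functions on $\T^m$, which has the AP, satisfies Condition L$(m,m^{-1/2})$. Hence the exponent cannot be smaller than $2$.
We do not know its best value. We also do not know whether $C^*(\Gamma)$ fails the AP for every nonamenable group $\Gamma$. Corollary \ref{IC1}
leaves open only the groups without free nonabelian subgroups.

\end{document}
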